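\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\LO}{LO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeop}{Homeo^+}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{Spaces of circular orders of surface groups, and generic rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the fundamental group of a closed surface, orientable or not, with Euler characteristic $\chi<0$. We show that the space $\CO(G)$ of left-invariant circular orders is a Cantor set when $\chi$ is even, and that its isolated points are dense when $\chi$ is odd. We also show that the actions of $G$ on the circle in an open dense set are faithful and locally rigid. This answers a question of Mann and Wolff, who proved for orientable surfaces that only the finitely many geometric semi-conjugacy classes are rigid. Both results come from a study of circular orders on groups that split over cyclic subgroups, which also gives faithful locally rigid actions of every hyperbolic limit group.

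\smallskip
\noindent\textbf{MSC classes:} 20F60, 37E10, 37C85, 20E08.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A free orbit of an action on the circle orders the acting group circularly, and every left-invariant circular order of a countable group $G$ arises in this way. Baik and Samperton \cite{BS} made the set $\CO(G)$ of these orders into a compact, totally disconnected, metrizable space. The first question about such a space is whether it has isolated points, since if it is nonempty and has none it is a Cantor set. They answered this for finitely generated abelian groups, made a conjecture for free products, and left the treatment of amalgamated products open. Mann and Rivas \cite{MR} then gave the question a dynamical meaning: an order is isolated exactly when the associated action is rigid in a strong local sense.

The known results on isolated circular orders mostly concern virtually free groups, where one can play ping-pong. Mann and Rivas found isolated orders on free groups of even rank, disproving the conjecture of \cite{BS}. Malicet, Mann, Rivas and Triestino \cite{MMRT} showed that there are none in odd rank. For other free products of cyclic groups see \cite{Mat17,JM}, and for the groups with finitely many circular orders see \cite{CMR}. For a closed hyperbolic surface, Alonso, Brum and Rivas \cite{ABR} proved that the space $\LO(G)$ of linear orders is a Cantor set. To our knowledge, the question for $\CO(G)$ was open for every such surface.

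We settle it here, and the answer depends on the surface. Let $G=\pi_1(\Sigma)$, where $\Sigma$ is closed and $\chi(\Sigma)<0$. \emph{If $\chi(\Sigma)$ is even, then $\CO(G)$ is a Cantor set. If $\chi(\Sigma)$ is odd, then the isolated points of $\CO(G)$ are dense.} These are Theorems \ref{thm:even} and \ref{thm:odd}. For example, $\langle a,b,c\mid a^2b^2c^2\rangle$ has a dense set of isolated circular orders, while its subgroup of index two corresponding to the orientation cover has none.

The same method describes the generic action of $G$. An action $\rho\in\Hom(G,\Homeop(S^1))$ is \emph{locally rigid} if all nearby actions are semi-conjugate to it. It is \emph{rigid} if its class is an isolated point in the space of semi-conjugacy classes. For orientable $\Sigma$, Mann \cite{Mann} proved that the geometric actions, which are the lifts of Fuchsian actions to finite covers of the circle, are rigid. Mann and Wolff \cite{MW} proved that up to semi-conjugacy there are no other rigid actions, and asked whether an action can be locally rigid without being rigid. Theorem \ref{thm:generic} shows that local rigidity is in fact typical: \emph{an open dense subset of $\Hom(G,\Homeop(S^1))$ consists of faithful, locally rigid actions.}

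We proceed as follows. Section \ref{sec:circles} considers circular orders on finitely many copies of $G$ at once. Allowing several orbits makes isolated orders much easier to construct. The isolated orders that we meet are discrete, and we count the cycles of the permutation that the successor map induces on the set of orbits. We call this number $\nu$.

Section \ref{sec:splittings} treats groups acting on trees with cyclic edge stabilizers. In \S\ref{ss:existence} we extend compatible orders from the vertex groups to the whole group, in the spirit of the amalgamation theorems of Bludov and Glass \cite{BG} and Clay and Ghaswala \cite{CG}. In \S\ref{ss:uniqueness} we study when the extension is unique, and compute $\nu$ modulo $2$. For a free group with one orbit, this amounts to the ping-pong criterion and the parity obstruction of \cite{MR,MMRT}, which are our models. Related combination arguments appear in \cite{Mat16,Ito,AAMMT}. In \S\ref{ss:abundance} we show that uniqueness can be forced by adding orbits. The resulting approximation theorem applies to all torsion-free hyperbolic groups with a cyclic hierarchy.

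Section \ref{sec:surfaces} specializes to surfaces. We prove generic local rigidity in \S\ref{ss:generic}. In \S\ref{ss:even} we show that every isolated order satisfies $\nu\equiv\chi(\Sigma)\pmod 2$. In \S\ref{ss:odd} we give a surgery that lowers $\nu$ by two, which produces isolated orders with a single orbit when $\chi(\Sigma)$ is odd.

\section{Circular orders on free $G$-sets}\label{sec:circles}
Throughout, $G$ is a torsion-free word-hyperbolic group, possibly trivial or infinite cyclic. The centralizer of each $\gamma\neq1$ is then infinite cyclic and malnormal. In particular, if $\langle g\gamma g^{-1}\rangle\cap\langle\gamma\rangle\neq1$, then $g$ commutes with $\gamma$.

\subsection{Cuts and jumps}
\begin{defn}
A \emph{$G$-circle} is a set $X$ with at least three points, a free action of $G$ with finitely many orbits, and an invariant circular order. It is \emph{rigid} if there is a finite subset, called a \emph{determining set}, on which no other invariant circular order of $X$ agrees with the given one.
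\end{defn}

For $G\neq 1$, the isolated points of $\CO(G)$ are the orders that make $G$ itself a rigid $G$-circle.

A \emph{cut} of a circularly ordered set $Y$ is a linear order on $Y$ that induces its circular order. We think of it as a place where new points can be put. If $Y\subset X$, then each point of $X\setminus Y$ and each cut of $X$ lies in a cut of $Y$. The points of $X$ in a cut $\kappa$ of $Y$ are linearly ordered, and $\kappa$ contains a \emph{lowest} and a \emph{highest} cut of $X$, respectively below and above all these points. An automorphism of the pair $(X,Y)$ that fixes $\kappa$ fixes both. Inside a cut or an arc we use the symbol $<$ and the words below and above.

A \emph{jump} is a pair $(y,y')$ of consecutive points, identified with the cut between them. Jumps of a $G$-circle have trivial stabilizers. A $G$-circle $X$ is \emph{discrete} if each point has a successor and a predecessor. The successor map $\sigma$ then commutes with $G$, and we call its orbits \emph{blocks}. We write $\nu(X)$ for the number of cycles of $\sigma$ on $X/G$, which is the number of $G$-orbits of blocks.

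The following is a version of \cite[Lemma 4.4]{BS}.

\begin{lem}\label{lem:insert}
Let $\kappa$ be a cut of a $G$-circle $X$, with stabilizer $K$. One can add a free orbit $Gz$ to $X$ so that $z$ lies in $\kappa$. For any one given $k\in K\setminus\{1\}$, one can prescribe whether $kz$ is above or below $z$.
\end{lem}

\begin{proof}
The group $K$ acts freely on the linearly ordered set $(X,\kappa)$, so it has a left order. Reversing this order changes the sign of $k$. Put $gz$ in the cut $g\kappa$, and order each set $gKz$ by the order of $K$.
\end{proof}

\subsection{Morse--Smale circles}
Call $\gamma\neq1$ \emph{periodic} on $X$ if some power $\gamma^q$, $q\geq1$, fixes a cut. Such a cut is called \emph{$\gamma$-periodic}. Periodicity can be checked on any nonempty $\gamma$-invariant subset. In the linear order given by a periodic cut, the convex hulls of the $\gamma^q$-orbits partition $X$. We call them the \emph{$\gamma$-intervals}, or $\langle\gamma\rangle$-intervals. An interval is \emph{positive} if $\gamma^q$ moves its points up, and \emph{negative} otherwise. None of this depends on the choice of $q$ or of the cut.

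Suppose that $\gamma$ has finitely many intervals. Then its periodic cuts are the cuts between adjacent intervals, and every other cut, in particular every jump, lies inside an interval. Adding points in such other cuts therefore changes neither the number of intervals nor their signs. We say that $\gamma$ is \emph{alternating} if it is periodic and has finitely many intervals, whose signs alternate around the circle.

\begin{lem}\label{lem:cyclic}
A $\langle\gamma\rangle$-circle $X$ on which $\gamma$ is alternating is rigid and discrete, and $\nu(X)$ is even.
\end{lem}

\begin{proof}
Let $\delta=\gamma^q$ fix a cut, and choose a point $x_i$ in the $i$-th interval. The segment between $x_i$ and $\delta x_i$ is finite, so $X$ is discrete and its blocks are the intervals. The element $\gamma$ rotates the intervals and preserves their signs, so $\nu(X)$ is even.

Take an invariant order that agrees with the given one on the union of the segments between $\delta^{-1}x_i$ and $\delta x_i$. In this order each arc $[x_i,x_{i+1}]$ is mapped into its interior by $\delta$ or by $\delta^{-1}$. This determines the order on the points $\delta^nx_i$. Every other point is a $\langle\delta\rangle$-translate of a point in one of the chosen segments, so the whole order is determined.
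\end{proof}

\begin{defn}
A $G$-circle is \emph{tame} if all stabilizers of cuts are cyclic and every nontrivial element is periodic with finitely many intervals. It is \emph{Morse--Smale} if it is tame, rigid and discrete, and every nontrivial element is alternating.
\end{defn}

A $G$-circle contained in a tame one is tame. For the trivial group every circle is Morse--Smale, with $\nu=1$. We need two ways of adding orbits.

\begin{lem}\label{lem:jump}
Let $Y\subset X$ be $G$-circles such that each point of $X\setminus Y$ lies in a jump of $Y$. If one of them is rigid, discrete or Morse--Smale, then so is the other. In the discrete case $\nu(X)=\nu(Y)$.
\end{lem}

\begin{proof}
A jump of $Y$ has trivial stabilizer, so it contains finitely many points of $X$. Given the remarks above, only rigidity needs proof. A determining set for $Y$, together with the ends and contents of one jump from each orbit of jumps, is a determining set for $X$. Conversely, any invariant order on $Y$ extends to $X$ by placing the contents of each original jump $(y,y')$ immediately above $y$. This extension is injective and continuous as a function of the order. Hence $Y$ is rigid if $X$ is.
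\end{proof}

\begin{lem}\label{lem:pad}
Let $X$ be tame and rigid, and let $\kappa$ be a cut with stabilizer $\langle\delta\rangle\neq1$. If the $\delta$-intervals adjacent to $\kappa$ have the same sign, add one orbit, forming in $\kappa$ an interval of the opposite sign. Otherwise add two orbits, forming in $\kappa$ two intervals such that the four signs alternate. The result is tame and rigid, and it is Morse--Smale if $X$ is.
\end{lem}

\begin{proof}
The new points in $g\kappa$ create new $\gamma$-intervals only if $g\kappa$ is $\gamma$-periodic. In that case $\gamma$ and $g\delta g^{-1}$ have the same intervals. So again only rigidity needs proof.

Choose a small arc $U$ about $\kappa$ with endpoints in $X$. Consider an order close to the one constructed. It induces the given order on $X$. A point of $U$ lying in a cut of $X$ other than $\kappa$ is then inside one of the two adjacent intervals, and $\delta$ moves it in the direction of that interval.

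In the first case, the new point $z$ still lies in $U$ and is still moved in the opposite direction, so it lies in $\kappa$. In the second case, suppose that the interval below $\kappa$ is positive. The new points $z_1<z_2$ lie in $U$, and $\delta$ moves $z_1$ down and $z_2$ up. So $z_1$ is not below $\kappa$ and $z_2$ is not above it, and both lie in $\kappa$. Their $\delta$-orbits have opposite signs and cannot interleave. In both cases the order is determined.
\end{proof}

\subsection{The dynamical perspective}
Every $G$-circle $X$ embeds in $S^1$, preserving the order and equivariantly for some action of $G$. Indeed, the completion of the lexicographically ordered set $X\times\QQ$ is a circle. We call such an action a \emph{realization} of $X$.

Let $D\subset X$ be finite. We say that a $G$-circle $X^+$ \emph{approximates $X$ on $D$} if there is an equivariant injection $X\to X^+$ that preserves the order on $D$. The injection need not preserve the order elsewhere.

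\begin{prop}\label{prop:dynamics}
Let $G$ be left-orderable, and let $\mathcal U$ be a neighborhood of an action $\rho$ of $G$ on $S^1$. There are a $G$-circle $X$ and a finite set $D\subset X$ with the following properties.
\begin{enumerate}
\item Every $\gamma\neq 1$ for which $\rho(\gamma)$ has rational rotation number is periodic on $X$.
\item If a Morse--Smale circle approximates $X$ on $D$, then $\mathcal U$ contains a nonempty open set of faithful, mutually semi-conjugate actions.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a left order on $G$. For a finite set $P$, any equivariant map $G\times P\to S^1$ induces an invariant circular order on $G\times P$: order points by their images, and break ties lexicographically using the left order and a fixed linear order on $P$.

Let $S\ni1$ be a finite generating set. Take a finite set $P\subset S^1$ such that $\rho(s)P$ is $\varepsilon$-dense for all $s\in S$. Let $X=G\times P$, ordered by $\pi(g,p)=\rho(g)p$, and let $D=S\times P$. A periodic point of $\rho(\gamma)$ gives a periodic cut just below its $\pi$-preimage, which proves (1).

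Let $X^+$ be a Morse--Smale circle that approximates $X$ on $D$, and let $\rho'$ be a realization, with embedding $\iota$. After a conjugation, $\iota|_D$ is as close as we like to $\pi|_D$. Then $\rho'(s)$ sends a point near $p$ to a point near $\rho(s)p$, for all $s\in S$ and $p\in P$. By monotonicity, $\rho'$ lies in the interior of $\mathcal U$ if $\varepsilon$ is small.

Let $F\subset X^+$ be a determining set that contains a jump from each orbit of jumps. For $\rho''$ near $\rho'$, let $\pi''\colon X^+\to S^1$ be the $\rho''$-equivariant map that agrees with $\iota$ on fixed orbit representatives. It is close to $\iota$ on $F$, so it induces the given order on $X^+$. It collapses no jump and $X^+$ is discrete, so it is injective. Hence $\rho''$ is faithful. Also, $\rho'$ and $\rho''$ have equivariantly order-isomorphic orbits, so they are semi-conjugate \cite[\S6]{Ghys}.
\end{proof}

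\section{Cyclic splittings}\label{sec:splittings}
Let $G$ act without inversions on a tree $T$ with at least one edge. Assume that the quotient is finite and that the edge stabilizers are cyclic, possibly trivial. The vertex stabilizers are again hyperbolic. A \emph{cell} is a vertex or an open edge.

For a maximal infinite cyclic subgroup $E$, the union of the edges whose stabilizers are nontrivial subgroups of $E$ is called a \emph{cylinder}, if it is nonempty. It is a subtree, because some nontrivial element fixes the path between any two of its edges. By malnormality, an element that takes one of its edges to another lies in $E$. So a cylinder has stabilizer $E$ and is finite. In particular, no nontrivial element fixes a ray.

\subsection{Existence}\label{ss:existence}
\begin{defn}
Let $X$ be a free $G$-set with finitely many orbits. A \emph{system of supports} assigns to each $x\in X$ a nonempty finite subtree $T_x$, with $T_{gx}=gT_x$. For a cell $w$ put $X_w=\{x\mid w\subset T_x\}$. We require each $X_w$ to have at least three points. A \emph{local order} is an equivariant family of circular orders on the sets $X_v$, for $v$ a vertex, such that for each edge $e=vv'$ the orders on $X_v$ and $X_{v'}$ agree on $X_e=X_v\cap X_{v'}$. An \emph{extension} is an invariant circular order on $X$ that induces all of them.
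\end{defn}

A local order makes each $X_w$ a $G_w$-circle. If $x\notin X_e$, then $T_x$ lies in one component of $T\setminus e$, and we say that $x$ is on that \emph{side} of $e$. By enlarging the supports, one can put any given finite subset of $X$ into any given $X_w$.

\begin{lem}\label{lem:extend}
Every local order has an extension. If, for some edge $e=vv'$, a cut of $X_e$ contains both a point of $X_v$ and a point of $X_{v'}$, then there are at least two extensions.
\end{lem}

\begin{proof}
Let $e=vv'$ and $x\in X_v\setminus X_e$. We first extend the local order when $e$ is added to $T_x$, and $ge$ to each $T_{gx}$. This adds the orbit $G_ex$ to $X_e$ and the orbit $G_{v'}x$ to $X_{v'}$. All other changes are translates of these.

Let $\kappa$ be the cut of $X_e$ that contains $x$, and let $\kappa'$ be the lowest cut of $X_{v'}$ in $\kappa$. The stabilizer of $\kappa$ in $G_e$ is a cyclic group $\langle k\rangle$, and it fixes $\kappa'$. By Lemma \ref{lem:insert}, we can add $G_{v'}x$ to $X_{v'}$ with $x$ in $\kappa'$, so that $k$, if nontrivial, moves $x$ in the same direction as it does in $X_v$. The two orders on $X_e\cup G_ex$ then agree.

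Repeat this so that each support exhausts $T$. In the limit each vertex carries a circular order on all of $X$. Adjacent vertices carry the same order, so this order is invariant.

We could have used the highest cut in the first step. If $\kappa$ contains a point of $X_{v'}$, this gives a different extension.
\end{proof}

\subsection{Uniqueness}\label{ss:uniqueness}
The following terminology is suggested by branched surfaces.

\begin{defn}
For $y\neq y'$, consider the union of the cells $w\subset T_y\cap T_{y'}$ such that $(y,y')$ is a jump of $X_w$. It is an open subset of the finite tree $T_y\cap T_{y'}$. Each of its components, labelled by the pair $(y,y')$, is a \emph{sector}. The \emph{entrances} of a sector are the vertices that lie in its closure but not in it. A sector is a \emph{source} if it has no entrance, and a \emph{saddle} if it has at least two.
\end{defn}

At an entrance $v$, the set $X_v$ has a point between $y$ and $y'$. The group $G$ acts freely on the sectors, with finitely many orbits.

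\begin{lem}\label{lem:nosaddle}
A local order with a unique extension has no saddles.
\end{lem}

\begin{proof}
Give $X$ the extended order. The extension remains unique when the supports are enlarged. Suppose there is a saddle, for a pair $(y,y')$, and let $v_0,\dots,v_m$ be the path between two of its entrances. If $m=1$, this contradicts Lemma \ref{lem:extend}.

If $m>1$, take $x\in X_{v_0}$ between $y$ and $y'$, and add the edge $v_0v_1$ to $T_x$. Wherever a translate $gx$ is added to a set $X_w$, it falls into the jump $(gy,gy')$, and this equals $(y,y')$ only if $g=1$. So there is now a saddle with entrances $v_1$ and $v_m$, and we conclude by induction on $m$.
\end{proof}

\begin{lem}\label{lem:parity}
Suppose that all $X_w$ are discrete and that there are no saddles. Then the sources are labelled by the pairs $(x,\sigma x)$, for an equivariant permutation $\sigma$ of $X$. The number of cycles of $\sigma$ on $X/G$ is congruent modulo $2$ to $\sum_w\nu(X_w)$, where $w$ runs over representatives of the orbits of cells.
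\end{lem}

\begin{proof}
Equivariantly choose a root for each sector: its entrance if it has one, and otherwise any of its vertices. Match each edge of the sector with its endpoint farther from the root. This is a bijection from the edges of the sector to its vertices other than the root.

Let $\mathcal V$ and $\mathcal E$ be the sets of pairs $(x,w)$ with $w$ a vertex, respectively an edge, of $T_x$. The successor maps of the $X_w$ give permutations $\sigma_{\mathcal V}$ and $\sigma_{\mathcal E}$ of these sets. Identify each jump with its lower end. The matching becomes an injection $\mathcal E\to\mathcal V$ that sends each edge of $T_x$ to one of its endpoints, and it misses exactly the roots of the sources. Since $T_x$ has one more vertex than it has edges, $x$ is the lower end of exactly one source. In the same way it is the upper end of exactly one. This defines $\sigma$.

Sending $x$ to the missed vertex of $T_x$, we obtain two bijections $L,R\colon\mathcal E\sqcup X\to\mathcal V$, from lower and upper ends respectively. They satisfy
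\[\sigma_{\mathcal V}\circ L=R\circ(\sigma_{\mathcal E}\sqcup\sigma).\]
Now pass to the finite quotients by $G$. On $T_x$, the maps $L$ and $R$ differ on the $d_x$ edges between their two missed vertices. There $R^{-1}L$ is a cycle of length $d_x+1$.

Orient the edges of $T$ invariantly. The maps $L$ and $R$ send the same number of elements of $\mathcal E/G$ to terminal endpoints, since both come from the same matching of jumps. Hence $\sum_{x\in X/G}d_x$ is even, and $R^{-1}L$ is an even permutation. It follows that $\sgn\sigma=\sgn\sigma_{\mathcal V}\sgn\sigma_{\mathcal E}$. A permutation of $n$ letters with $m$ cycles has sign $(-1)^{n-m}$, and $|X/G|+|\mathcal E/G|=|\mathcal V/G|$. The congruence follows.
\end{proof}

Call a local order \emph{good} if it satisfies the following conditions.
\begin{itemize}
\item[(V)] For each vertex $v$, the $G_v$-circle $X_v$ is Morse--Smale.
\item[(E)] If $v$ is an endpoint of $e$ and $G_e\neq1$, then $X_e$ meets every $G_e$-interval of $X_v$.
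\item[(S)] There are no saddles.
\end{itemize}
Under (V) and (E), each $X_e$ is finite or is as in Lemma \ref{lem:cyclic}, and each point of $X_v\setminus X_e$ lies in a jump of $X_e$.

\begin{prop}\label{prop:combine}
A good local order has a unique extension. The resulting $G$-circle $X$ is Morse--Smale, its jumps are the labels of the sources, and $\nu(X)\equiv\sum_w\nu(X_w)\pmod2$. Moreover:
\begin{enumerate}
\item[(a)] For each cell $w$, each $x\in X\setminus X_w$ lies in a jump of $X_w$. The sector of this jump has an entrance on the path from $w$ to $T_x$.
\item[(b)] No jump of $X_e$ contains points from both sides of $e$.
\item[(c)] Suppose that $\gamma$ is loxodromic on $T$ and that $\kappa$ is an attracting fixed cut of $\gamma$. Then $T_x$ converges to the attracting end of the axis of $\gamma$ as $x$ approaches $\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an extension. We prove (a) by following the path from $T_x$ to $w$. It holds at the first edge. Suppose it holds at an edge. The jump containing $x$ is then also a jump at the next vertex, which would otherwise be a second entrance. Suppose it holds at a vertex $v$, with jump $(y,y')$, and let $e$ be the next edge. If $y,y'\in X_e$, we stay in the same sector. If not, the cut of $X_e$ that contains $x$ also contains $y$ or $y'$. So it is a jump, and $v$ is an entrance of its sector. This proves (a). Statement (b) follows from (a) and (S).

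The argument computes the position of $x$ relative to each $X_v$ from the local order alone. So the orientation $\ord(x,y,y')$ is determined whenever $T_y$ meets $T_{y'}$. Any two points are joined by a chain of such pairs, and the identity
\[\ord(x,y,y'')=\ord(x,y,y')+\ord(x,y',y'')-\ord(y,y',y'')\]
determines all orientations by induction. So the extension is unique. It is rigid because the $X_v$ are rigid. By (a), the label of a source is a jump of $X$. Lemma \ref{lem:parity} now shows that $X$ is discrete and has no other jumps, and it gives $\nu(X)$ modulo $2$.

A nontrivial element of $G_v$ is alternating on $X_v$, hence on $X$ by (a). Now let $\gamma$ be loxodromic. We claim that there are edges $e,e'$ on its axis and a finite set $F\subset X$ such that each arc of $X\setminus F$ misses $X_e$ or $X_{e'}$. If an edge $e$ of the axis has trivial stabilizer, take $e'=e$ and $F=X_e$. Otherwise, since cylinders are finite, the axis has two edges $e,e'$ in different cylinders that meet at a vertex $v$. As $X_v$ is tame, $G_e$ and $G_{e'}$ have no common periodic cut in $X_v$. So small arcs about the $G_e$-periodic cuts miss $X_{e'}$. Let $F$ consist of their endpoints and the finitely many points of $X_e$ outside them. This proves the claim.

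Let $X^+$ be the set of points on the attracting side of both $e$ and $e'$, and $X^-$ the set of points on the repelling side of both. By (b), no arc of $X\setminus F$ meets both $X^+$ and $X^-$. For each $x$ we have $\gamma^{\pm n}x\in X^{\pm}$ for all large $n$.

If $\gamma$ had irrational rotation number in a realization, there would be arbitrarily late backward iterates of $x$ between any two forward iterates. This is impossible, so $\gamma$ is periodic. Each $\gamma$-interval meets $X^+$ and $X^-$, hence meets $F$, so there are finitely many intervals. A cut between two intervals of the same sign would be approached by $X^+$ from one side and by $X^-$ from the other. So $\gamma$ is alternating.

In the situation of (c), a small arc $U$ about $\kappa$ meets $X^+$ and so misses $X^-$. The arcs $\gamma^nU$ shrink to $\kappa$ and miss $\gamma^nX^-$. Since supports have bounded diameter, (c) follows.

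Finally, let $K$ be the stabilizer of a cut. If $K$ contains a loxodromic element $\gamma$, then by (c) it fixes an end of the axis of $\gamma$. For $g\in K$ the commutator $[g,\gamma]$ then fixes a ray, so it is trivial. Hence $K$ is cyclic. If $K$ has no loxodromic element, each finitely generated subgroup of $K$ fixes a vertex $v$ and a cut of $X_v$, and so is cyclic. Then $K$ is abelian, hence cyclic.
\end{proof}

\begin{cor}\label{cor:free}
If $G$ is free, then every rigid $G$-circle $X$ is Morse--Smale, and $\nu(X)\equiv\chi(G)\pmod2$.
\end{cor}

\begin{proof}
We may assume $G\neq1$. Let $T$ be a Cayley tree, and choose supports so that some $X_v$ contains a determining set. All $X_w$ are finite, with $\nu(X_w)=1$. The local order is good by Lemma \ref{lem:nosaddle}.
\end{proof}

\begin{cor}\label{cor:good}
Suppose that the vertex groups of $T$ are free and that its edge groups are infinite cyclic. Let $X$ be a rigid $G$-circle on which the generators of the edge groups are alternating. Then the local order is good for all sufficiently large supports. In particular $X$ is Morse--Smale, and $\nu(X)\equiv\chi(G)\pmod2$.
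\end{cor}

\begin{proof}
Take the supports so large that some $X_{v_0}$ contains a determining set $D$ and each $X_e$ meets every $G_e$-interval of $X$. Then (E) holds, (S) holds by Lemma \ref{lem:nosaddle}, and each $X_e$ is rigid by Lemma \ref{lem:cyclic}.

A sufficiently small change of the order on $X_v$, made equivariantly along the orbit of $v$, alters neither the orders on the $X_e$ nor the order on $D$. It therefore gives a local order. This extends by Lemma \ref{lem:extend}, and the extension must be the original order. So $X_v$ is rigid, and Corollary \ref{cor:free} gives (V). Finally, $\sum_w\nu(X_w)\equiv\sum_v\chi(G_v)=\chi(G)$.
\end{proof}

\subsection{Abundance}\label{ss:abundance}
Saddles can be removed at the cost of new orbits.

\begin{lem}\label{lem:desaddle}
A local order that satisfies \textup{(V)} and \textup{(E)} can be made good by adding finitely many orbits.
\end{lem}

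\begin{proof}
Let $S$ be a saddle for $(y,y')$, with entrances $v_1,\dots,v_k$. Remove from $T$ the edge of $S$ at $v_i$, and let $B_i$ be the component that contains $v_i$. Add an orbit $Gz$ with
\[T_z=S\cup(B_1\cap T_{y'})\cup\bigcup_{i\geq2}(B_i\cap T_y).\]
Over $S$, put $z$ between $y$ and $y'$. Over $B_1$, put it immediately below $y'$. Over the other $B_i$, put it immediately above $y$. Extend this equivariantly.

A jump that belongs to a translate of $S$ receives one new point. Any other jump receives at most one point next to its lower end and at most one next to its upper end, and we order these accordingly. The rules agree on edges, so we obtain a local order. It satisfies (V) and (E) by Lemma \ref{lem:jump}.

Consider an old sector that is not a translate of $S$. If its upper end is $y'$, it contains no edge of $S$, so it is contained in $B_1$ or disjoint from $B_1$. In the first case $y'$ is replaced by $z$ in its label, and otherwise $y'$ is kept. The same holds for a lower end $y$ and the other $B_i$, and for translates. So the sector survives, with the same entrances.

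The remaining new jumps make up two orbits of sectors. The sector of $(y,z)$ is $S\cup\bigcup_{i\geq2}(B_i\cap T_y)$, with the single entrance $v_1$. The sector of $(z,y')$ is $S\cup(B_1\cap T_{y'})$, with entrances $v_2,\dots,v_k$. Repeating the operation removes all saddles.
\end{proof}

We define \emph{cyclic hierarchies} recursively. The trivial group has the empty hierarchy. A hierarchy for another group consists of an action on a tree as above, together with a hierarchy for the stabilizer of one vertex in each orbit. The \emph{edge groups} of a hierarchy are those occurring at any of its finitely many levels.

\begin{thm}\label{thm:approx}
Let $G$ have a cyclic hierarchy, and let $X$ be a $G$-circle on which the generators of its nontrivial edge groups are periodic. Then for each finite $D\subset X$ there is a Morse--Smale $G$-circle that approximates $X$ on $D$.
\end{thm}

\begin{proof}
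We use induction on the hierarchy, the trivial group being clear. Choose supports in the top tree $T$ such that $D$ lies in some $X_{v_0}$, and such that each $T_x$ contains every cylinder with which it shares an edge. For a cylinder $C$ with stabilizer $E$, the sets $X_e$ with $e\subset C$ are then all equal to one $E$-circle $X_C$. We arrange (V) and (E) in three steps.

\emph{The edges.} The circle $X_C$ has finitely many $E$-intervals. Suppose that a cut $\kappa$ of $X_C$ separates two of the same sign. Use Lemma \ref{lem:insert} to add a point $z$ in the lowest cut of $X$ inside $\kappa$, forming an interval of the opposite sign, and put $T_z=C$. This adds just $Ez$ to $X_C$, and does not affect the other orbits of cylinders. After finitely many such additions, $E$ alternates on $X_C$ for every $C$. All the $X_e$ are now rigid.

\emph{The vertices.} For one vertex $v$ in each orbit, replace $X_v$ by a Morse--Smale approximation, and give the new points the support $\{v\}$. There are finitely many $G_v$-orbits of edges at $v$. So we can choose the approximation to preserve the order on each adjacent $X_e$, and on $D$ if $v=v_0$. This gives a local order that satisfies (V).

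\emph{Matching the intervals.} Let $v$ be a vertex of a cylinder $C$, and let $\kappa$ be a periodic cut of $X_C$. Let $n(v,C,\kappa)$ be the number of $(E\cap G_v)$-intervals of $X_v$ that lie in $\kappa$. It is even, since signs alternate on both $X_v$ and $X_C$.

Apply Lemma \ref{lem:pad} to the lowest cut of $X_v$ in $\kappa$, again giving the new points the support $\{v\}$. This raises $n(v,C,\kappa)$ by two. Since $X_v$ is tame, no cut of $X_v$ is periodic for two cylinders, so $n$ changes only on the $G$-orbit of the triple $(v,C,\kappa)$. There are finitely many orbits of triples. We can therefore make all values of $n$ equal to a single number $N$.

For $e=vv'\subset C$ and $i\leq N$, the $i$-th intervals in $\kappa$ of $X_v$ and of $X_{v'}$ now have the same sign. Add a point with support $e\cup\{v,v'\}$, placing it in a jump of each of these two intervals, and extend equivariantly. Because the signs agree, so do the two orders on the enlarged $X_e$. Do this in turn for each orbit of triples $(e,\kappa,i)$. Then (E) holds, and (V) is preserved by Lemma \ref{lem:jump}.

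Lemma \ref{lem:desaddle} and Proposition \ref{prop:combine} complete the proof.
\end{proof}

Amalgams and HNN extensions of locally indicable groups over cyclic subgroups are locally indicable \cite{Howie}. So a group with a cyclic hierarchy is left-orderable \cite{BH}, and Proposition \ref{prop:dynamics} gives

\begin{cor}\label{cor:localrigid}
Let $G$ have a cyclic hierarchy. Every action of $G$ on $S^1$ in which the edge groups have rational rotation numbers lies in the closure of an open set of faithful, locally rigid actions. \qed
\end{cor}

This applies in particular to the trivial action. Hyperbolic limit groups have cyclic hierarchies \cite{Sela}, so each of them has faithful, locally rigid actions.

\section{Surface groups}\label{sec:surfaces}
From now on $G=\pi_1(\Sigma)$, where $\Sigma$ is a closed surface with $\chi(\Sigma)<0$. By a \emph{curve} we mean a two-sided simple closed curve that does not bound a disk. It may bound a M\"obius band. The tree dual to a curve has infinite cyclic edge groups and free vertex groups. It is therefore the top of a cyclic hierarchy whose only nontrivial edge groups are those of the curve.

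The surface $\Sigma$ contains a one-holed torus. Let $a,b$ be standard generators of its fundamental group.

\subsection{Generic rigidity}\label{ss:generic}
The next argument follows the treatment of irrational rotation numbers in \cite{MW}.

\begin{lem}\label{lem:rational}
For every action of $G$ on $S^1$, some curve has rational rotation number.
\end{lem}

\begin{proof}
The elements $a$, $[a,b]$ and $a^Nb$ are all represented by curves. Suppose that $a$ has irrational rotation number, and let $\mu$ be its invariant probability measure. If $b$ preserves $\mu$, then the rotation number is a homomorphism on $\langle a,b\rangle$ and vanishes on $[a,b]$.

Otherwise, lift $a$, $b$ and $\mu$ to $\RR$, and let $H$ be a distribution function of $\mu$. It is continuous and nondecreasing, with $H(x+1)=H(x)+1$ and $H(ax)=H(x)+\theta$ for an irrational $\theta$. The function $H(bx)-H(x)$ is not constant. Choose integers $m,N$ such that $m-N\theta$ lies in the interior of its range. Then $H(a^Nbx)-H(x+m)$ takes both signs, so $a^Nb$ has a fixed point on the circle.
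\end{proof}

Together with Corollary \ref{cor:localrigid}, this proves

\begin{thm}\label{thm:generic}
There is an open dense subset of $\Hom(G,\Homeop(S^1))$ that consists of faithful, locally rigid actions. \qed
\end{thm}

For orientable $\Sigma$, the actions near the trivial one have Euler number zero. They are not geometric, hence not rigid \cite{MW}. So local rigidity does not imply rigidity.

\subsection{Even Euler characteristic}\label{ss:even}
\begin{prop}\label{prop:rigidMS}
Every rigid $G$-circle $X$ is Morse--Smale, and $\nu(X)\equiv\chi(\Sigma)\pmod2$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rational}, applied to a realization, some curve is periodic on $X$. Theorem \ref{thm:approx} gives a Morse--Smale circle that approximates $X$ on a determining set. The injection of $X$ then preserves the whole order, so $X$ is tame.

Apply Lemma \ref{lem:pad} repeatedly, at cuts between $a$-intervals of the same sign. We obtain a rigid circle $X'\supset X$ on which $a$ is alternating. It is Morse--Smale by Corollary \ref{cor:good}, applied to the curve $a$. In particular $b$ is alternating on $X'$.

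No nontrivial power of $b$ is conjugate to a power of $a$. Since stabilizers of cuts are cyclic, the points of $X'\setminus X$ lie in cuts of $X$ that are not $b$-periodic. Hence $b$ is already alternating on $X$. Now apply Corollary \ref{cor:good} to $X$ and the curve $b$.
\end{proof}

\begin{thm}\label{thm:even}
If $\chi(\Sigma)$ is even, then $\CO(G)$ is a Cantor set.
\end{thm}

\begin{proof}
The space is nonempty, compact, metrizable and totally disconnected. An isolated point would be a rigid $G$-circle with one orbit. By Proposition \ref{prop:rigidMS} it would be discrete with $\nu$ even, whereas a single orbit forces $\nu=1$.
\end{proof}

\subsection{Odd Euler characteristic}\label{ss:odd}
To pass from several orbits to one, we merge the cycles of $\sigma$ three at a time. We say that two points are \emph{in the same cycle} if their blocks are in the same $G$-orbit.

Let $X$ be a rigid $G$-circle with $\nu(X)\geq3$, and let $Z$ be a block. Its stabilizer acts on it by powers of $\sigma$, with finitely many orbits. So the stabilizer is an infinite cyclic group $\langle\gamma\rangle$, and $Z$ is a $\gamma$-interval, which we take to be positive. By Lemma \ref{lem:jump}, deleting all but one of the orbits in $GZ$ affects neither rigidity nor $\nu$. We do this, so that $Z=\langle\gamma\rangle z$ and $\sigma z=\gamma z$. Put $X^0=X\setminus Gz$, and let $I_-$ and $I_+$ be the $\gamma$-intervals just below and just above $Z$.

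\begin{lem}\label{lem:three}
Neither $I_-$ nor $I_+$ is a translate of $Z$. There are $y\in I_-$ and $t\in I_+$ such that $y,z,t$ are in three different cycles.
\end{lem}

\begin{proof}
We first show that a $\gamma$-interval $I$ that misses some orbit $O$ is a block. The interval $I$ is a union of blocks, and it lies in one cut of $O$. This cut is fixed by $\gamma$ and by the stabilizer of any block $Z'\subset I$. By tameness these have a common nontrivial power, so they have the same intervals, and $I=Z'$.

Next, suppose that two $\gamma$-intervals are blocks and that $g$ takes one to the other. Both stabilizers are cyclic and contain $\gamma$, so $g$ commutes with $\gamma$. Hence $g$ rotates the $\gamma$-intervals and preserves their signs. This excludes $gZ=I_\pm$. It also excludes $gI_-=I_+$ when these are blocks. Indeed, every $\gamma$-interval would then be a block, and $\langle\gamma\rangle$ would have finite index in $G$.

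So those of $I_-,Z,I_+$ that are blocks are in different cycles, and the others meet every cycle. Since $\nu(X)\geq3$, the lemma follows.
\end{proof}

In a hyperbolic metric on $\Sigma$, every closed geodesic crosses some simple closed geodesic transversally. If the latter is one-sided, we replace it by the boundary of a neighborhood. Thus there is a curve on whose dual tree $T$ the element $\gamma$ is loxodromic. Let $A$ be its axis.

\begin{lem}\label{lem:position}
Let $D\subset X^0$ be finite. There is a system of supports in $T$ that induces a good local order, such that:
\begin{enumerate}
\item $D$ is contained in some $X_v$, and $T_z$ is a fundamental segment for $\gamma$ in $A$;
\item for some edge $e\subset T_z$, if $(p,z)$ and $(z,q)$ are the jumps of $X_e$ at $z$, then $p,z,q$ are in three different cycles.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{prop:rigidMS} and Corollary \ref{cor:good}, all sufficiently large supports give good local orders. Start with such supports, with $D$ in some $X_v$. Let $y,t$ be as in Lemma \ref{lem:three}. As $k\to+\infty$, the points $\gamma^{-k}y$ and $\gamma^kt$ of $X^0$ converge to the lower and the upper end of $Z$, respectively. By Proposition \ref{prop:combine}(c), the supports of points near these two ends converge to the repelling and the attracting end of $A$, respectively.

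\emph{Enlarging the supports of $X^0$.} Each $X_w$ contains only finitely many points of any $gZ$. So the convex hull in $X$ of each block of $X_w$ contains points of $X^0$. Enlarge the supports until $X_w\cap X^0$ meets each of these hulls, for every cell $w$. Then every point of $X$ lies in $X_w\cap X^0$ or in one of its jumps. By Lemma \ref{lem:jump}, conditions (V) and (E) will continue to hold however we change $T_z$.

\emph{Shrinking $T_z$.} Replace $T_z$ by a fundamental segment of $A$. We check that property (b) of Proposition \ref{prop:combine} survives. This gives (S), because two entrances of a sector would violate (b) at any edge between them.

Fix an edge $e$. If $e\not\subset gA$, then $gZ$ and all points near its two ends are now on the same side of $e$. If $e\subset gA$, then exactly one point of $gZ$ is now in $X_e$. The points of $gZ$ below it are on the same side as the points near the lower end, and similarly above it.

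Suppose that two points in one jump of the new $X_e$ are on opposite sides. By the last paragraph we may take both in $X^0$. The points of the old $X_e$ between them lie in finitely many blocks $gZ$, each with $e\not\subset gA$. The side does not change across these blocks. By (b) for the old supports, it does not change between them either. This is a contradiction, so the new local order is good. Its extension is unique, so it remains good when supports are enlarged.

\emph{Choosing the neighbors.} Fix $e\subset T_z$. Enlarge $T_y$ by a path to $A$, followed by a long segment of $A$ in the attracting direction. Enlarge $T_t$ likewise, in the repelling direction. As the segments grow, $X_e$ acquires points $\gamma^{-k}y$ arbitrarily close to the lower end of $Z$.

Whatever the lengths, the points of $X_e\setminus Gy$ belong to a fixed set. It consists of finitely many $G_e$-orbits of points, and of sequences $(g\gamma^kt)_{k\geq0}$ with $e\subset gA$. Such a sequence converges to the upper end of $gZ$. This is not the lower end of $Z$, since $gZ\neq I_-$. By tameness all these ends lie inside $G_e$-intervals, where $G_e$ acts properly. So the fixed set does not accumulate at the lower end of $Z$. Hence $p\in Gy$ once the segments are long enough. By symmetry, $q\in Gt$.
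\end{proof}

\begin{prop}\label{prop:surgery}
For each finite $D\subset X^0$ there is a rigid $G$-circle $X'$ that approximates $X^0$ on $D$ and has $\nu(X')=\nu(X)-2$.
\end{prop}

\begin{proof}
Take the supports and $e,p,q$ from Lemma \ref{lem:position}. Let $T^-$ and $T^+$ be the repelling and attracting sides of $e$, and write $T_x^\pm=T_x\cap T^\pm$. The jump $(p,z)$ of $X_e$ contains $\gamma^{-1}z$, so the entrance of its sector is in $T^-$. Similarly, the entrance of the sector of $(z,q)$ is in $T^+$.

Replace the orbit of $z$ by the orbits of three new points $z_1,z_2,z_3$, with
\[T_{z_1}=T_p^-\cup e\cup T_z^+,\qquad T_{z_2}=T_p^-\cup e\cup T_q^+,\qquad T_{z_3}=T_z^-\cup e\cup T_q^+.\]
Place them as follows, and extend equivariantly.
\begin{itemize}
\item Over $T^-$, put $z_3$ in the place of $z$, and put $z_1<z_2$ immediately above $p$.
\item Over $T^+$, put $z_1$ in the place of $z$, and put $z_2<z_3$ immediately below $q$.
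\end{itemize}
Both rules give $p<z_1<z_2<z_3<q$ over $e$, so this is a local order. As a $G_v$-circle, each $X_v$ has only gained orbits in jumps. Hence (V) and (E) hold.

The two sectors of $(p,z)$ and $(z,q)$ through $e$ are replaced by four.
\begin{itemize}
\item The sector of $(p,z_1)$ is $T_p^-\cup e$ together with the part of the sector of $(p,z)$ in $T^+$. It is a source.
\item The sector of $(z_1,z_2)$ is $T_p^-\cup e$ together with the part of the sector of $(z,q)$ in $T^+$. It has one entrance.
\item Symmetrically, the sector of $(z_2,z_3)$ has one entrance, and that of $(z_3,q)$ is a source.
\end{itemize}
Any other old sector with lower end $p$, upper end $q$, or either end $z$ lies in $T^-$ or in $T^+$. As in Lemma \ref{lem:desaddle}, it survives with the same entrances, and only its label changes. In $T^-$, a lower end $p$ becomes $z_2$, and $z$ becomes $z_3$. In $T^+$, an upper end $q$ becomes $z_2$, and $z$ becomes $z_1$. The same holds for translates. So there are no saddles, and Proposition \ref{prop:combine} gives a rigid circle $X'$ with the original order on $D$.

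It remains to read off the new successor map from the sources. The source $(p,\sigma p)$ lies in $T^-$ and becomes $(z_2,\sigma p)$. The source $(\sigma^{-1}q,q)$ lies in $T^+$ and becomes $(\sigma^{-1}q,z_2)$. The source $(z,\gamma z)$ lies in $T^+\cap\gamma T^-$ and becomes $(z_1,\gamma z_3)$. On $G$-orbits, the new successor map therefore has the cycle
\[p\to z_1\to z_3\to q\to\dots\to\sigma^{-1}q\to z_2\to\sigma p\to\dots\to p.\]
This replaces the three cycles of $p$, $z$ and $q$, and the other cycles are unchanged.
\end{proof}

\begin{thm}\label{thm:odd}
If $\chi(\Sigma)$ is odd, then the isolated points are dense in $\CO(G)$.
\end{thm}

\begin{proof}
Let $c\in\CO(G)$, and let $D\subset G$ be finite. By Lemma \ref{lem:rational} and Theorem \ref{thm:approx}, some rigid $G$-circle $X$ approximates $(G,c)$ on $D$. Choose one with $\nu(X)$ as small as possible, and let $O\subset X$ be the image of $G$. By Proposition \ref{prop:rigidMS}, $\nu(X)$ is odd.

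If $\nu(X)\geq3$, choose a block $Z$ that misses $O$. Proposition \ref{prop:surgery} then contradicts the choice of $X$. So $\nu(X)=1$, and each point of $X\setminus O$ lies in a jump of $O$. By Lemma \ref{lem:jump}, the order on $O$ is an isolated point of $\CO(G)$. It agrees with $c$ on $D$.
\end{proof}

Section \ref{sec:splittings} applies to any cyclic hierarchy. For surfaces we also used the freedom to change the splitting, which allowed us to avoid edge groups with irrational rotation number or with adjacent intervals of the same sign. We expect that this freedom is not essential.

\begin{conj}
Let $G$ be a nontrivial torsion-free hyperbolic group with a cyclic hierarchy. Then $\CO(G)$ is a Cantor set if and only if $\chi(G)$ is even.
\end{conj}

\begin{thebibliography}{AAMMT}

\bibitem[AAMMT]{AAMMT} J. Alonso, S. Alvarez, D. Malicet, C. Meni\~no Cot\'on and M. Triestino, \emph{Ping-pong partitions and locally discrete groups of real-analytic circle diffeomorphisms, I: Construction}, J. Comb. Algebra \textbf{8} (2024).

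\bibitem[ABR17]{ABR} J. Alonso, J. Brum and C. Rivas, \emph{Orderings and flexibility of some subgroups of $\mathrm{Homeo}_+(\RR)$}, J. Lond. Math. Soc. \textbf{95} (2017).

\bibitem[BS15]{BS} H. Baik and E. Samperton, \emph{Spaces of invariant circular orders of groups}, arXiv:1508.02661.

\bibitem[BG09]{BG} V. V. Bludov and A. M. W. Glass, \emph{Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup}, Proc. Lond. Math. Soc. \textbf{99} (2009).

\bibitem[BH72]{BH} R. G. Burns and V. W. D. Hale, \emph{A note on group rings of certain torsion-free groups}, Canad. Math. Bull. \textbf{15} (1972).

\bibitem[CG19]{CG} A. Clay and T. Ghaswala, \emph{Free products of circularly ordered groups with amalgamated subgroup}, J. Lond. Math. Soc. \textbf{100} (2019).

\bibitem[CMR17]{CMR} A. Clay, K. Mann and C. Rivas, \emph{On the number of circular orders on a group}, arXiv:1704.06242.

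\bibitem[Ghy01]{Ghys} \'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. \textbf{47} (2001), 329--407.

\bibitem[How82]{Howie} J. Howie, \emph{On locally indicable groups}, Math. Z. \textbf{180} (1982).

\bibitem[Ito16]{Ito} T. Ito, \emph{Construction of isolated left orderings via partially central cyclic amalgamation}, Tohoku Math. J. \textbf{68} (2016).

\bibitem[JM24]{JM} C. Jibiki and S. Maruyama, \emph{Isolated circular orders on free products of cyclic groups}, arXiv:2410.16932.

\bibitem[MMRT19]{MMRT} D. Malicet, K. Mann, C. Rivas and M. Triestino, \emph{Ping-pong configurations and circular orders on free groups}, Groups Geom. Dyn. \textbf{13} (2019); arXiv:1709.02348.

\bibitem[Man15]{Mann} K. Mann, \emph{Spaces of surface group representations}, Invent. Math. \textbf{201} (2015); arXiv:1309.2905.

\bibitem[MR18]{MR} K. Mann and C. Rivas, \emph{Group orderings, dynamics, and rigidity}, Ann. Inst. Fourier \textbf{68} (2018); arXiv:1607.00054.

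\bibitem[MW24]{MW} K. Mann and M. Wolff, \emph{Rigidity and geometricity for surface group actions on the circle}, Geom. Topol. \textbf{28} (2024), 2345--2398.

\bibitem[Mat14]{Mat16} S. Matsumoto, \emph{Basic partitions and combinations of group actions on the circle: a new approach to a theorem of Kathryn Mann}, arXiv:1412.0397.

\bibitem[Mat17]{Mat17} S. Matsumoto, \emph{Isolated circular orders of $\mathrm{PSL}(2,\ZZ)$}, arXiv:1711.09209.

\bibitem[Sel01]{Sela} Z. Sela, \emph{Diophantine geometry over groups I: Makanin--Razborov diagrams}, Publ. Math. IH\'ES \textbf{93} (2001).

\end{thebibliography}

\end{document}
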